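\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\Sph{{\mathbb S}}
\def\A{{\mathcal A}}
\def\F{{\mathcal F}}
\def\H{{\mathcal H}}
\def\K{{\mathcal K}}
\def\N{{\mathcal N}}
\def\cP{{\mathcal P}}
\def\R{{\mathcal R}}
\def\T{{\mathcal T}}
\def\Fo{{\mathrm F}}
\def\M{{\mathsf M}}
\def\out{{\rm out}}
\def\inn{{\rm in}}
\def\loc{{\rm loc}}
\def\bp{{\mathbf p}}
\def\bq{{\mathbf q}}
\def\bn{{\mathbf n}}
\def\bx{{\mathbf x}}
\def\by{{\mathbf y}}

\title{\Huge{Collision Theory for\\ String-Localized Massless Particles}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Massless particles with infinite spin can be created from the vacuum in spacelike cones, but not in bounded regions. They escape the known forms of collision theory, which need either a mass gap or compactly localized fields. We show that the massless Wigner particles of any twisted-local, Poincar\'e covariant net with a vacuum that is cyclic for spacelike cones have incoming and outgoing collision states. These states form Fock spaces, transform covariantly, do not depend on the directions of the strings, and are norm limits of truncated Haag-Ruelle approximants. Any number of massless particles can also be added to a massive Wigner particle. Thus every such theory has an $S$-matrix for its infinite spin particles. As an application, collisions of locally generated particles never produce infinite spin particles, either singly or in groups.

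We assume no infrared regularity and no Bisognano-Wichmann property. The spacetime dimension is any $s+1\geq 3$.
\end{abstract}

\section{Introduction}
A collision experiment records transitions between configurations of freely moving particles. Before one can ask, beyond perturbation theory, whether a particle interacts, one has to find these configurations in the Hilbert space of the theory. We do this here for massless particles whose fields are localized along strings, and in particular for those with infinite spin.
\smallskip

\noindent
{\it Infinite spin particles.}
Among the massless representations in Wigner's list \cite{W}, those with infinite spin admit no Wightman fields \cite{Y}. They do admit states localized in spacelike cones \cite{BGL}, and free fields localized along half-lines \cite{MSY}. Longo, Morinelli and Rehren \cite{LMR} proved that the unbounded localization cannot be avoided: under the Bisognano-Wichmann property, the vectors obtained by applying compactly localized operators to the vacuum carry no infinite spin representation.

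Their paper ends by asking how these particles might interact, with each other and with ordinary matter. The framework proposed there is a net of von Neumann algebras on wedges whose vacuum is cyclic for spacelike cones. Schroer \cite{Sch} has argued, on perturbative grounds, that infinite spin matter does not react with normal matter. To our knowledge, neither the question nor this answer could so far be expressed in terms of collision amplitudes, because the collision states had not been constructed.
\smallskip

\noindent
{\it Earlier collision theories.}
There are two extensions of Haag-Ruelle theory that come close (see \cite{BD} for a survey). Buchholz and Fredenhagen \cite{BF} allow localization in spacelike cones, and Duell \cite{Du} in wedges, but they need an isolated mass shell. The gap makes the one-particle approximants converge fast enough to beat the growth of the operator norms. Buchholz \cite{B1,B3} allows massless particles in four dimensions, but needs compact localization. His method uses Huygens' principle and, for Bosons, the decay of vacuum correlations \cite{AHR}; a later version \cite{AD} uses the energy bounds of \cite{B4}. These estimates rest on the commutativity of distant translates of an operator.

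For infinite spin particles both tools are missing. There is no gap, and any two translates of a spacelike cone overlap.
\smallskip

\noindent
{\it Terminology.}
A wedge is a Poincar\'e transform of $\{x\in\RR^{s+1}: x_s>|x_0|\}$. A spacelike cone with apex $a$ is a region $C=a+\bigcup_{t>0}tO$, where $O$ is an open double cone whose closure is spacelike to the origin. The \emph{celestial sphere} $\Sph$ is the set of lightlike vectors $n=(1,\bn)$, $|\bn|=1$. An open, resp.\ closed, \emph{cap} is a set $\{n\in\Sph: n\cdot e<0\}$, resp.\ $\{n\in\Sph: n\cdot e\leq0\}$, with $e$ spacelike. We write $\Sigma^c$ for the complement of $\Sigma$ in $\Sph$.
\smallskip

\noindent
{\it Collision states exist for all massless particles.}
Let $\F$ be a twisted-local, Poincar\'e covariant net on $\H$, with positive energy and a unique vacuum $\Omega$ that is cyclic for spacelike cones. Let $\H_1$ be the subspace of mass zero orthogonal to $\Omega$, and $\Fo$ the Fock space over $\H_1$. Let $\H_{\rm p}$ be spanned by $\Omega$ and by the eigenvectors of the mass operator with positive eigenvalue. Our main result, Theorem \ref{main}, gives canonical Poincar\'e covariant isometries
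\[
\M^{\out},\ \M^{\inn}:\ \Fo\otimes\H_{\rm p}\longrightarrow\H\ ,
\]
and hence a scattering operator $S=\M^{\out\,*}\M^{\inn}$. It describes the collisions of arbitrarily many massless particles, with one another and with one massive particle. Nothing is assumed about spins, multiplicities, or the rest of the mass spectrum.

The isometries are characterized by an asymptotic condition. Take a selfadjoint $A\in\F(C)$ and average it far out along the light cone,
\[
A_T=T^{(s-1)/2}\int dt\,h(t)\int_\Sph dn\,f(n)\,A(Tt\,n)\ ,
\]
over directions $n$ that point along the cone $C$. For suitable $A$, the vector $A_T\Omega$ tends to a one-particle vector $\psi$. If $A^r_T$ is the spectral truncation of $A_T$ at height $r$, then
\[
\lim_{r\to\infty}\ \limsup_{T\to\infty}\ \big\|A^r_T\,\M^\out\Psi-\M^\out a^*(\psi)\Psi\big\|=0
\]
for every configuration $\Psi$ with no massless particle in a cap that carries $f$. The limit depends on $\psi$ only, and not on $A$ or on the cone $C$.
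\smallskip

\noindent
{\it Strategy of proof.}
We do not estimate products of the operators $A_T$. We consider instead the von Neumann algebra $\R(D)$ generated by operators that can be localized arbitrarily far out along the light rays in an open set $D\subset\Sph$. These algebras are translation invariant, and they commute for disjoint sets. Positivity of the energy then makes the vacuum an exact product state on them. A truncation argument shows that $\R(D)$ creates every massless particle with direction in $D$. The collision states are therefore tensor products, and the Fock structure comes from refining partitions of the sphere.

Two ingredients go back to Buchholz. He controls asymptotic fields through their commutation with a cyclic algebra lying in the future \cite{B1}, and he obtains product states from positivity of the energy for waves in two dimensions \cite{B2}; see also \cite{DT}, and \cite{Dr} for a related argument on null planes. For local nets in four dimensions, Alazzawi and Dybalski \cite{AD} proved that massive particles are vacua for the massless asymptotic fields. Our Proposition \ref{massive} is the counterpart for cones, proved without energy bounds.
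\smallskip

\noindent
{\it Infinite spin particles are not produced.}
The theorem of \cite{LMR} leaves open whether local operations can create infinite spin particles in pairs, since a pair has positive invariant mass. Combining the collision theory with the dilation argument of \cite{LMR}, we show in Section \ref{sec:inf} that they cannot. We do not decide whether infinite spin particles can scatter among themselves.

\section{Nets and their vacuum state}
\label{sec:nets}
Let $s\geq2$, and let $\H$ be a separable Hilbert space, with scalar product linear in the second argument. We consider an isotonous map $W\mapsto\F(W)$ from wedges to von Neumann algebras on $\H$, and put
\[
\F(X)\equiv\bigcap_{W\supset X}\F(W)
\]
for every region $X$ contained in a wedge. We assume:
\begin{enumerate}\itemsep0mm
\item {\it Covariance and positive energy}: there is a strongly continuous unitary representation $U$ of the universal cover of the Poincar\'e group with $U(g)\F(W)U(g)^*=\F(gW)$. The translations $U(x)=e^{iP\cdot x}$ have spectrum in the closed forward cone $\overline V_+$.
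\item {\it Vacuum}: a $U$-invariant unit vector $\Omega$ spans the translation invariant vectors.
\item {\it Twisted locality}: there is a selfadjoint unitary $\Gamma$ that commutes with $U$, fixes $\Omega$ and normalizes every $\F(W)$, such that $Z\F(W')Z^*\subset\F(W)'$ with $Z=(1+i\Gamma)/(1+i)$.
\item {\it Cone cyclicity}: $\Omega$ is cyclic for $\F(C)$ for every spacelike cone $C$.
\end{enumerate}
A net given on spacelike cones is included, on defining $\F(W)$ by additivity.

We write $A(x)=U(x)AU(x)^*$ and $\omega=\langle\Omega,\cdot\,\Omega\rangle$, and denote closed linear spans by square brackets. Two von Neumann algebras normalized by $\Gamma$ \emph{twist-commute} if $Z\N_2Z^*\subset\N_1'$. Equivalently, their odd elements anticommute and all other pairs of homogeneous elements commute; so the relation is symmetric.

We call a von Neumann algebra $\N$ \emph{stationary} if it is normalized by $\Gamma$ and by all translations. Then $e_\N\in\N$ denotes the projection onto $[\N'\Omega]$. The first part of the next lemma is a standard consequence of the spectrum condition.

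\begin{lemma}\label{prod}
Let $\N$ be stationary.
\begin{itemize}\itemsep0mm
\item[$(a)$] $e_\N Xe_\N=\omega(X)e_\N$ for $X\in\N$. A unit vector induces the state $\omega$ on $\N$ iff it belongs to $e_\N\H$.
\item[$(b)$] $e_\N$ commutes with every algebra that twist-commutes with $\N$.
\item[$(c)$] If $\N_1,\dots,\N_k$ are stationary and twist-commute pairwise, then
\[
X_1\Omega\otimes\dots\otimes X_k\Omega\otimes\chi\longmapsto X_1\cdots X_k\,\chi\ ,\qquad X_i\in\N_i\ ,
\]
extends to an isometry of $[\N_1\Omega]\otimes\dots\otimes[\N_k\Omega]\otimes\bigcap_ie_{\N_i}\H$ into $\H$.
\end{itemize}
\end{lemma}
\begin{proof}
$(a)$ For $X\in\N$ and $Y\in\N'$ we have
\[
\langle X^*\Omega,e^{-itP_0}Y\Omega\rangle=\langle Y^*\Omega,e^{itP_0}X\Omega\rangle\ ,\qquad t\in\RR\ .
\]
The two sides are Fourier transforms of measures supported on opposite half-lines, so these measures are concentrated at $0$. As $\Ker P_0=\CC\Omega$\footnote{Here $\Ker$ denotes the null space. On the spectrum of $P$, $p_0=0$ implies $p=0$.}, we get $\omega(XY)=\omega(X)\omega(Y)$. Taking $Y=Y_1^*Y_2$ gives the formula. For the converse implication in the second statement, use $\omega(e_\N)=1$.

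$(b)$ $e_\N$ lies in $\N$ and commutes with $\Gamma$, hence with $Z$.

$(c)$ By $(b)$, the vector $X_2\cdots X_k\chi$ lies in $e_{\N_1}\H$. So $(a)$ gives
\[
\langle X_1'\cdots X_k'\chi',X_1\cdots X_k\chi\rangle=\langle X'_1\Omega,X_1\Omega\rangle\,\langle X_2'\cdots X_k'\chi',X_2\cdots X_k\chi\rangle\ ,
\]
and we iterate.
\end{proof}

We write $\xi_1\times\dots\times\xi_k\times\chi$ for the image of $\xi_1\otimes\dots\otimes\xi_k\otimes\chi$. The following rules hold for $\xi_i=X_i\Omega$, and so in general by continuity. A factor $\xi_i=\Omega$ may be dropped. Exchanging two adjacent homogeneous factors $\xi_i$ changes the sign if both are odd, and has no effect otherwise. The product equals $\xi_1\times(\xi_2\times\dots\times\chi)$. It does not change if $\N_i$ is replaced by a stationary subalgebra whose cyclic subspace contains $\xi_i$.

The second lemma replaces bounds on operator norms. For a selfadjoint $A$ and $r>0$ we put $A^r\equiv A\,1_{[-r,r]}(A)$.

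\begin{lemma}\label{trunc}
Let $\T_T$, $T>0$, be a decreasing family of von Neumann algebras with intersection $\T$, and let $\Omega$ be cyclic for $\T_{T_0}'$ for some $T_0$. Let $A_T\in\T_T$ be selfadjoint, with $A_T\Omega\to\psi$ in norm as $T\to\infty$. Put
\[
\varepsilon(r)\equiv\limsup_{T\to\infty}\|A_T^r\Omega-\psi\|\ .
\]
\begin{itemize}\itemsep0mm
\item[$(a)$] $\varepsilon(r)\to0$ as $r\to\infty$, and there are selfadjoint $X_j\in\T$ with $X_j\Omega\to\psi$.
\item[$(b)$] If the unit vector $\Phi$ induces $\omega$ on $\T$, then $\Phi'=\lim_jX_j\Phi$ exists and
\[
\limsup_{T\to\infty}\|A_T^r\Phi-\Phi'\|\leq\varepsilon(r)\ .
\]
\end{itemize}
\end{lemma}
\begin{proof}
$(a)$ Let $q_T$ be the spectral projection of $A_T$ for the complement of $[-r,r]$. Then $\|q_T\Omega\|\leq\|A_T\Omega\|/r$ and $(A_T-A_T^r)\Omega=q_TA_T\Omega$. If $Y\in\T_{T_0}'$ and $T\geq T_0$, then $q_T$ commutes with $Y$, so
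\[
\|q_TA_T\Omega\|\leq\|A_T\Omega-Y\Omega\|+\|Y\|\,\|A_T\Omega\|/r\ .
\]
Hence $\varepsilon(r)\leq\|\psi-Y\Omega\|+\|Y\|\,\|\psi\|/r$. The first term can be made arbitrarily small, so $\varepsilon(r)\to0$. A weak cluster point $X_j$ of $A_T^j$, $T\to\infty$, is selfadjoint, belongs to $\T$, and satisfies $\|X_j\Omega-\psi\|\leq\varepsilon(j)$.

$(b)$ The limit exists because $\|X\Phi\|=\|X\Omega\|$ for $X\in\T$. For fixed $r$ and $j$, the operators $Q_T=(A_T^r-X_j)^2\in\T_T$ are uniformly bounded, and their weak cluster points lie in $\T$. So $\langle\Phi,Q_T\Phi\rangle-\omega(Q_T)\to0$, and
\[
\limsup_T\|(A_T^r-X_j)\Phi\|=\limsup_T\|(A_T^r-X_j)\Omega\|\leq\varepsilon(r)+\|X_j\Omega-\psi\|\ .
\]
Now let $j\to\infty$.
\end{proof}

\section{The algebras at null infinity}
For $n,m\in\Sph$ we have $n\cdot m=|\bn-{\mathbf m}|^2/2$. If $n\neq m$, then
\begin{equation}\label{wedge}
W=\{x: n\cdot x<\alpha,\ m\cdot x>\beta\}\ ,\qquad W'=\{x: n\cdot x>\alpha,\ m\cdot x<\beta\}
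\end{equation}
are a wedge and its spacelike complement, for any $\alpha,\beta\in\RR$. The Poincar\'e group acts on $\Sph$ through the action of its Lorentz part on light rays. This action preserves caps and null sets.

To a spacelike cone $C=a+\bigcup_{t>0}tO$ we attach the sets
\[
D_\pm(C)\equiv\{n\in\Sph:\ \pm\, n\cdot y>0\ \ \forall\,y\in\overline O\}\ .
\]
They are disjoint open caps, as one sees by testing with the two tips of $O$. On $C$ we have $n\cdot x<n\cdot a$ if $n\in D_-(C)$, and $n\cdot x>n\cdot a$ if $n\in D_+(C)$. So $D_-(C)$ consists of the directions pointing along the cone, and $D_+(C)$ of those pointing away from it.

\begin{lemma}\label{sep}
Let $K$ be a closed cap and $\Sigma\subset K^c$ a compact set. There is a spacelike cone $C$, with any given apex, such that $K\subset D_-(C)$ and $\Sigma\subset D_+(C)$. The same holds with $D_+$ and $D_-$ exchanged.
\end{lemma}
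\begin{proof}
Enlarge $K$ concentrically to an open cap $\{n\cdot e<0\}$ whose closure misses $\Sigma$. Take for $O$ a small double cone around $e$, resp.\ $-e$.
\end{proof}

An \emph{outgoing pair} $(C,K)$ is a spacelike cone $C$ together with a closed cap $K\subset D_-(C)$. We define
\[
\T_T(C,K)\equiv\bigvee_{t\geq T,\ n\in K}\F(C+tn)\ ,\qquad \T(C,K)\equiv\bigcap_{T>0}\T_T(C,K)\ ,
\]
and call $\T(C,K)$ the \emph{tail algebra} of the pair. A Lorentz transformation rescales the vectors of $\Sph$ by factors bounded away from $0$ and $\infty$. Therefore $U(g)\T(C,K)U(g)^*=\T(gC,gK)$.

\begin{lemma}\label{causal}
Let $(C,K)$ be an outgoing pair, with apex $a$. Let $X$ be a region such that
\begin{itemize}\itemsep0mm
\item[$(i)$] $n\cdot x>n\cdot a$ for all $n\in K$ and $x\in X$;
\item[$(ii)$] $m\cdot x$ is bounded above on $X$ for some $m\in D_+(C)$.
\end{itemize}
Then $\F(X)$ twist-commutes with $\T_T(C,K)$ for large $T$. In particular, $\Omega$ is cyclic for $\T_T(C,K)'$ for large $T$.
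\end{lemma}
\begin{proof}
Since $m\notin K$, we have $m\cdot n\geq\delta>0$ for $n\in K$. Choose $\beta>\sup_Xm\cdot x$, and $T$ with $m\cdot a+T\delta\geq\beta$. For $n\in K$ and $t\geq T$, take the wedge \eqref{wedge} with $\alpha=n\cdot a$. Then $C+tn\subset W$ and $X\subset W'$, which proves the first statement. For the second, take for $X$ the cone $2a-C$ opposite to $C$, and use $Z\Omega=\Omega$.
\end{proof}

\begin{lemma}\label{comm}
Let $(C_1,K_1)$ and $(C_2,K_2)$ be outgoing pairs with
\[
K_1\subset D_+(C_2)\ ,\qquad D_+(C_1)\cap D_-(C_2)\neq\emptyset\ .
\]
Then their tail algebras twist-commute, wherever the apices $a_1,a_2$ lie.
\end{lemma}
\begin{proof}
The caps $K_1$ and $K_2$ are disjoint. So there is $T$ such that $n\cdot a_2+t\,n\cdot n'\geq n\cdot a_1$ for all $n\in K_1$, $n'\in K_2$ and $t\geq T$. For such $n'$ and $t$, the region $X=C_2+tn'$ satisfies condition $(i)$ of Lemma \ref{causal} for the pair $(C_1,K_1)$. It satisfies $(ii)$ with any $m\in D_+(C_1)\cap D_-(C_2)$. Hence $\T(C_1,K_1)$ twist-commutes with all these algebras $\F(X)$, which generate $\T_T(C_2,K_2)$.
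\end{proof}

The freedom to move the apices lets us form stationary algebras. For a non-empty open set $D\neq\Sph$ and a subset $\Sigma\subset D$, put
\[
\R(\Sigma,D)\equiv\bigvee\big\{\T(C,K):\ (C,K)\ \text{outgoing},\ K\subset\Sigma,\ D^c\subset D_+(C)\big\}\ ,\qquad \R(D)\equiv\R(D,D)\ .
\]
The first argument restricts the light rays, and the second restricts the strings.

\begin{proposition}\label{celestial}
The algebras $\R(\Sigma,D)$ are stationary and increase with both arguments. We have $U(g)\R(D)U(g)^*=\R(gD)$. If $D_1\cap D_2=\emptyset$, then $\R(D_1)$ and $\R(D_2)$ twist-commute.
\end{proposition}
\begin{proof}
Only the last statement does not follow at once from the definition. If $(C_i,K_i)$ is one of the pairs generating $\R(D_i)$, then $K_1\subset D_2^c\subset D_+(C_2)$ and $K_2\subset D_+(C_1)\cap D_-(C_2)$. So Lemma \ref{comm} applies.
\end{proof}

\section{Massless particles are created at null infinity}
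Let $E_1$ be the spectral projection of $P$ for $\partial V_+\smallsetminus\{0\}$, and $\H_1=E_1\H$. On $\H_1$ the direction $\hat P=P/P_0$ takes values in $\Sph$. We denote its spectral measure by $E$.

The measure $E$ vanishes on every Lebesgue null set $N$. Indeed, by Fubini's theorem, the average of $\|E(RN)\psi\|^2$ over the rotations $R$ is zero for every $\psi$. By separability $E(RN)=0$ for some $R$, and $E(N)=0$ follows by covariance. In particular, points and boundaries of caps can be neglected.

Let $(C,K)$ be an outgoing pair. An \emph{outgoing family for} $\psi\in E(K)\H_1$ is a family of selfadjoint operators $A_T\in\T_T(C,K)$ with $A_T\Omega\to\psi$ in norm. We now construct such families.

Put $\gamma=(s-1)/2$. Fix a non-negative $h\in C_c^\infty((1,2))$ with $(2\pi)^\gamma\int h(t)t^{-\gamma}dt=1$, and let $\hat h(u)=\int h(t)e^{itu}dt$. We call $A$ \emph{regular} if $A\Omega$ is orthogonal to $\Omega$ and lies in the domain of $P_0^{-\gamma}$. For regular $A$ and $f\in C(\Sph)$, put
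\begin{equation}\label{psi}
\psi_{A,f}\equiv e^{i\pi\gamma/2}f(\hat P)P_0^{-\gamma}E_1A\Omega\ .
\end{equation}

\begin{proposition}\label{one}
Let $(C,K)$ be an outgoing pair, $A\in\F(C)$ selfadjoint and regular, and $f$ real and continuous with support in $K$. Then
\[
A_T\equiv T^\gamma\int dt\,h(t)\int_\Sph dn\,f(n)\,A(Tt\,n)
\]
is an outgoing family for $\psi_{A,f}$. The vectors $\psi_{A,f}$ obtained in this way are total in $E(K)\H_1$.
\end{proposition}
\begin{proof}
The operator $A_T$ is selfadjoint and lies in $\T_T(C,K)$. We have $A_T\Omega=\mu_T(P)A\Omega$, with
\[
\mu_T(p)=T^\gamma\int_\Sph f(n)\,\hat h(Tp\cdot n)\,dn\ .
\]
For $0\neq p\in\overline V_+$, write $\bp=|\bp|\bn_p$ with a unit vector $\bn_p$. Then
\[
p\cdot n=(p_0-|\bp|)+\tfrac12|\bp|\,|\bn-\bn_p|^2\ \geq\ \tfrac14\,p_0\,|\bn-\bn_p|^2\ .
\]
Since $|\hat h(u)|\leq c(1+|u|)^{-\gamma-1}$ and $\dim\Sph=2\gamma$, we obtain $|\mu_T(p)|\leq c'p_0^{-\gamma}$, uniformly in $T$.

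If $p$ is timelike, then $p\cdot n\geq p_0-|\bp|>0$, so $\mu_T(p)\to0$. If $p$ is lightlike, we rescale the sphere around $\bn_p$ by the factor $(Tp_0)^{1/2}$ and find
\[
\mu_T(p)\longrightarrow f(p/p_0)\,p_0^{-\gamma}\int_{\RR^{s-1}}\hat h(|z|^2/2)\,dz=e^{i\pi\gamma/2}f(p/p_0)\,p_0^{-\gamma}\ .
\]
The last integral is evaluated by inserting $e^{-\delta|z|^2/2}$ and letting $\delta\downarrow0$; it equals $\int h(t)(2\pi i/t)^\gamma dt$. As $A$ is regular, dominated convergence gives $A_T\Omega\to\psi_{A,f}$.

For totality, let $a$ be the apex of $C$ and $y\in C-a$, so that $C+y\subset C$. Fix an integer $N\geq\gamma$. For selfadjoint $B\in\F(C)$, the operator
\begin{equation}\label{diff}
A=\sum_{j=0}^N(-1)^j\binom Nj B(jy)\in\F(C)
\end{equation}
satisfies $A\Omega=(1-U(y))^NB\Omega$. The function $p_0^{-\gamma}(1-e^{ip\cdot y})^N$ is bounded on $\overline V_+\smallsetminus\{0\}$, so $A$ is regular. Suppose $\xi\in E(K)\H_1$ is orthogonal to all the resulting vectors $\psi_{A,f}$. By cone cyclicity, the spectral measure of $\xi$ is concentrated on $\{p\cdot y\in2\pi\mathbb Z\}$. Using also $\sqrt2\,y$, it is concentrated on $\{p\cdot y=0\}$. But $n\cdot y<0$ for $n\in K$, so $\xi=0$.
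\end{proof}

\begin{corollary}\label{create}
For every outgoing pair we have $E(K)\H_1\subset[\T(C,K)\Omega]$. Consequently $E(K)\H_1\subset[\R(K,D)\Omega]$ for every closed cap $K\subset D$, and $E(D)\H_1\subset[\R(D)\Omega]$.
\end{corollary}
\begin{proof}
The first inclusion follows from Proposition \ref{one} and Lemma \ref{trunc} $(a)$, whose hypothesis holds by Lemma \ref{causal}. The second follows by Lemma \ref{sep} with $\Sigma=D^c$. The third holds because $D$ is a countable union of closed caps.
\end{proof}

\section{Massive particles carry no radiation}
The states to which we shall add massless particles are those that look like the vacuum at future null infinity. They form the closed subspace
\[
\H_0^\out\equiv\bigcap_{D\ \text{open cap}}e_{\R(D)}\H\ .
\]
It contains $\Omega$ and is invariant under $U$ and $\Gamma$. For $\mu>0$, let $E^{(\mu)}$ be the spectral projection of the mass operator for the point $\mu$, and put $\H_{\rm p}=\CC\Omega\oplus\bigoplus_{\mu>0}E^{(\mu)}\H$. The eigenvalues may be embedded in the continuous spectrum.

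\begin{proposition}\label{massive}
$\H_{\rm p}\subset\H_0^\out$.
\end{proposition}
\begin{proof}
Fix $\mu>0$ and an open cap $D$. By Lemma \ref{prod} $(a)$, it suffices to show that
\begin{equation}\label{goal}
\langle\chi',X\chi\rangle=\omega(X)\langle\chi',\chi\rangle\ ,\qquad\chi,\chi'\in E^{(\mu)}\H\ ,\ X\in\R(D)\ .
\end{equation}
By density, we may assume that $X$ lies in the algebra generated by finitely many of the tail algebras defining $\R(D)$, and that $\chi'$ has compact momentum support.

By Lemma \ref{sep}, there is a cone $C$ with apex $0$ such that $\overline D\subset D_+(C)$ and $D_-(C)$ contains a point $m\notin\overline D$. Take $b$ far enough up the time axis. Then for every $x\in b+V_+$, the region $C+x$ satisfies the hypotheses of Lemma \ref{causal}, with this $m$, for each of our finitely many pairs. Thus every $B\in Z\F(C)Z^*$ satisfies
\begin{equation}\label{late}
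[B(x),X]=0\ ,\qquad x\in b+V_+\ .
\end{equation}

Put $\epsilon(\bp)=(\bp^2+\mu^2)^{1/2}$. Choose $g\in C_c^\infty(\RR^s)$, and $h_1\in C_c^\infty((1,2))$ with integral one. Define
\[
k_T(x)=\frac{h_1(x_0/T)}{T(2\pi)^s}\int g(\bp)e^{-i\epsilon(\bp)x_0+i\bp\cdot\bx}d\bp\ ,\qquad B_T=\int k_T(x)B(x)\,dx\ .
\]
Then
\[
\varphi_T(p)\equiv\int k_T(x)e^{ip\cdot x}dx=g(\bp)\,\hat h_1\big(T(p_0-\epsilon(\bp))\big)\ ,
\]
so $B_T\Omega\to\chi\equiv g({\mathbf P})E^{(\mu)}B\Omega$. These vectors $\chi$ are total in $E^{(\mu)}\H$.

Choose a real $\rho\in C_c^\infty(\RR^s)$ equal to $1$ on the momentum support of $\chi'$. Choose $v<1$ larger than the maximum of $|\nabla\epsilon|$ on a closed ball containing the supports of $g$ and $\rho$. By non-stationary phase, $k_T(x)$ decreases faster than any power of $|x_0|+|\bx|$ on $\{|\bx|\geq vx_0\}$, uniformly in $T\geq1$. Hence the integral of $|k_T|$ over the complement of $b+V_+$ tends to zero, and $\|[B_T,X]\|\to0$ by \eqref{late}. Therefore
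\[
\langle\chi',X\chi\rangle=\lim_T\langle\chi',B_TX\Omega\rangle=\omega(X)\langle\chi',\chi\rangle+\lim_T\langle\chi',B_T\xi\rangle\ ,
\]
where $\xi=X\Omega-\omega(X)\Omega$ is orthogonal to $\Omega$. It remains to show that the last limit is zero.

For $p=(\epsilon(\bp),\bp)$ and $q\in\overline V_+$, define $c_T$ by Fourier transformation in $\bp$:
\[
\sigma_T(\bp,q)\equiv\rho(\bp)\varphi_T(p-q)=\int c_T(\by,q)e^{i\bp\cdot\by}d\by\ .
\]
We claim that
\begin{equation}\label{doi}
\langle\chi',B_T\xi\rangle=\int\big\langle e^{-i{\mathbf P}\cdot\by}\chi',\,B\,c_T(\by,P)\xi\big\rangle\,d\by\ .
\end{equation}
Indeed, write $\rho(\bp)e^{ip\cdot x}=\int w(\by,x)e^{i\bp\cdot\by}d\by$. The $L^1$-norm of $w(\cdot,x)$ is polynomially bounded in $x$, and $c_T(\by,q)=\int k_T(x)w(\by,x)e^{-iq\cdot x}dx$. Since $k_T$ is a Schwartz function, \eqref{doi} follows from $\langle\chi',B(x)\xi\rangle=\langle U(-x)\chi',BU(-x)\xi\rangle$ and Fubini's theorem.

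On the support of $\sigma_T$, both $\bp$ and $\bp-\bq$ lie in the chosen ball. There the function $\nu=\epsilon(\bp)-\epsilon(\bp-\bq)-q_0$ satisfies
\[
\nu\leq-(1-v)q_0\ ,\qquad|\partial_\bp^\alpha\nu|\leq c_\alpha q_0\quad(|\alpha|\geq1)\ ,
\]
because $|\bq|\leq q_0$. Now $\sigma_T=\rho(\bp)g(\bp-\bq)\hat h_1(T\nu)$, and $\hat h_1$ is a Schwartz function. So every $\bp$-derivative of $\sigma_T$ is bounded by a constant times $(1+Tq_0)^{-1}$, whence
\[
|c_T(\by,q)|\leq c\,(1+|\by|)^{-s-1}(1+Tq_0)^{-1}\ .
\]
By \eqref{doi}, $|\langle\chi',B_T\xi\rangle|\leq c'\|(1+TP_0)^{-1}\xi\|$, which tends to zero.
\end{proof}

\section{The Fock structure}
Let $\Fo$ be the tensor product of the symmetric Fock space over the even part of $\H_1$ and the antisymmetric Fock space over its odd part. We denote its vacuum by $\Omega_\Fo$ and its creation operators by $a^*(\psi)$. For a Borel set $\Sigma\subset\Sph$, let $\Fo(\Sigma)\subset\Fo$ be the Fock space over $E(\Sigma)\H_1$.

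A \emph{configuration} is a vector of $\Fo\otimes\H_0^\out$. The group and $\Gamma$ act on configurations by second quantization on the first factor and by restriction on the second. We abbreviate
\[
\psi_1\cdots\psi_k\,\chi\equiv a^*(\psi_1)\cdots a^*(\psi_k)\Omega_\Fo\otimes\chi\ .
\]
Such a configuration is \emph{elementary} if $\psi_i\in E(K_i)\H_1$ with pairwise disjoint closed caps $K_i$. Since $E$ has no atoms, the directions of $k$ particles are almost surely distinct. So, for open $D$, the elementary configurations with all $K_i\subset D$ are total in $\Fo(D)\otimes\H_0^\out$.

\begin{proposition}\label{fock}
There is a unique isometry $\M^\out:\Fo\otimes\H_0^\out\to\H$ such that
\begin{equation}\label{def}
\M^\out(\psi_1\cdots\psi_k\,\chi)=\psi_1\times\dots\times\psi_k\times\chi
\end{equation}
whenever $k\geq0$ and $\psi_i\in E(D_i)\H_1$ with pairwise disjoint open caps $D_i$. Here the product is that of Lemma \ref{prod} for the algebras $\R(D_i)$. This isometry intertwines the actions of the group and of $\Gamma$.
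\end{proposition}
\begin{proof}
By a \emph{partition} we mean a finite family $\cP$ of disjoint non-empty open sets, each contained in an open cap, whose union has full measure in $\Sph$. Partitions are directed by refinement. Let $\Fo_\cP\subset\Fo$ be the subspace with at most one particle in each cell. Once the cells are ordered, $\Fo_\cP$ is canonically the tensor product of the spaces $\CC\oplus E(D)\H_1$, $D\in\cP$.

By Corollary \ref{create}, each of these spaces is isometric to the subspace $\CC\Omega\oplus E(D)\H_1$ of $[\R(D)\Omega]$. Moreover $\H_0^\out\subset e_{\R(D)}\H$ for every cell. So Proposition \ref{celestial} and Lemma \ref{prod} $(c)$ give an isometry
\[
\M_\cP:\Fo_\cP\otimes\H_0^\out\to\H
\]
which satisfies \eqref{def} when the $D_i$ are distinct cells. The order of the cells is irrelevant, because the two sides of \eqref{def} obey the same sign rule.

If $\cP'$ refines $\cP$, then $\Fo_\cP\subset\Fo_{\cP'}$ and $\M_{\cP'}$ extends $\M_\cP$. To see this, split each $\psi_i\in E(D_i)\H_1$ into its components in the cells $D'\subset D_i$ of $\cP'$. Both sides of \eqref{def} are multilinear, and the product is unchanged when $\R(D_i)$ is replaced by its subalgebra $\R(D')$.

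The union of the spaces $\Fo_\cP$ is dense, because it contains the $k$-particle vectors whose directions are bounded away from one another. So the maps $\M_\cP$ extend to a single isometry $\M^\out$. Every family of disjoint open caps is part of a partition, which gives \eqref{def}. Uniqueness follows from the totality of the elementary configurations.

Finally, $U(g)$ maps $\R(D)$ to $\R(gD)$ and $E(D)$ to $E(gD)$, and it preserves $\Omega$ and $\H_0^\out$. Hence it respects both sides of \eqref{def}. The same is true of $\Gamma$.
\end{proof}

The next corollary says that the observables of the outgoing particles, for instance their Weyl operators or the spectral projections of their number, are found at null infinity. For an open cap $D$, we identify $\Fo$ with $\Fo(D)\otimes\Fo(D^c)$ by writing the particles in $D$ first.

\begin{corollary}\label{obs}
For every bounded operator $b$ on $\Fo(D)$ there is $X\in\R(D)$ with $X\M^\out=\M^\out(b\otimes1\otimes1)$.
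\end{corollary}
\begin{proof}
Let $\Psi_1\in\Fo(D)$ and $\Psi_2\in\Fo(D^c)\otimes\H_0^\out$. Then $\M^\out(\Psi_1\otimes\Omega)\in[\R(D)\Omega]$, $\M^\out\Psi_2\in e_{\R(D)}\H$, and
\[
\M^\out(\Psi_1\otimes\Psi_2)=\M^\out(\Psi_1\otimes\Omega)\times\M^\out\Psi_2\ ,
\]
with the product for $\R(D)$. For elementary configurations with caps in $D$, resp.\ outside $\overline D$, this follows from \eqref{def}, Proposition \ref{celestial} and Lemma \ref{prod}; it extends by continuity.

On $[\R(D)\Omega]$, the projection $e_{\R(D)}$ has range $\CC\Omega$. So $\R(D)$ restricts to the algebra of all bounded operators on this space. Choose $X$ with $X\M^\out(\Psi_1\otimes\Omega)=\M^\out(b\Psi_1\otimes\Omega)$ for all $\Psi_1$, and use $X(\xi\times\Phi)=(X\xi)\times\Phi$.
\end{proof}

\section{The collision states do not depend on the strings}
So far each particle was created with a string that points away from all the other particles. We now remove this restriction. A configuration \emph{avoids} the closed cap $K$ if it lies in $\Fo(K^c)\otimes\H_0^\out$. In that case $\|a^*(\psi)\Psi\|=\|\psi\|\,\|\Psi\|$ for $\psi\in E(K)\H_1$.

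\begin{proposition}\label{strings}
Let $K$ be a closed cap, $D\supset K$ any open cap, and $\Psi$ a configuration avoiding $K$. Then, with $\N=\R(K,D)$:
\begin{itemize}\itemsep0mm
\item[$(a)$] $\M^\out\Psi\in e_\N\H$;
\item[$(b)$] $\M^\out a^*(\psi)\Psi=\psi\times\M^\out\Psi$ for $\psi\in E(K)\H_1$, with the product for $\N$.
\end{itemize}
\end{proposition}
\begin{proof}
By linearity and continuity, we may assume that $\Psi=\psi_1\cdots\psi_k\,\chi$ is elementary, with caps $K_i$ disjoint from $K$. We argue by induction on $k$, for all $K$ and $D$ at once.

First, $(a)$ implies $(b)$ for the same $\Psi$. Choose disjoint open caps $D_0\supset K$ and $D_i\supset K_i$, with $D_0\subset D$. By \eqref{def}, the identity in $(b)$ holds with the product for $\R(D_0)$. The algebra $\R(K,D_0)$ is contained both in $\R(D_0)$ and in $\N$, and its cyclic subspace contains $\psi$ by Corollary \ref{create}. So the products for $\R(D_0)$ and for $\N$ agree.

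For $k=0$, statement $(a)$ holds because $\N\subset\R(D)$. Let $k\geq1$, and write $\Psi=a^*(\psi_1)\Psi'$. By Lemma \ref{sep} there is a cone $C_1$ with
\[
K\subset D_+(C_1)\ ,\qquad K_1\cup D^c\subset D_-(C_1)\ .
\]
Then $\T(C_1,K_1)\subset\R(K_1,K^c)$, and $\psi_1\in[\T(C_1,K_1)\Omega]$. The induction hypothesis $(b)$, for the caps $K_1\subset K^c$, gives
\[
\M^\out\Psi\in[\T(C_1,K_1)\,\M^\out\Psi']\ .
\]
On the other hand, every pair $(C,K')$ generating $\N$ satisfies $K'\subset D_+(C_1)$ and $D^c\subset D_+(C)\cap D_-(C_1)$. By Lemma \ref{comm}, $\T(C_1,K_1)$ twist-commutes with $\N$, so it commutes with $e_\N$. As $\M^\out\Psi'\in e_\N\H$ by the induction hypothesis $(a)$, we conclude that $\M^\out\Psi\in e_\N\H$.
\end{proof}

We can now state the main result.

\begin{theorem}\label{main}
Let $\F$ be a net with properties 1--4, in space dimension $s\geq2$. There is a unique isometry $\M^\out:\Fo\otimes\H_0^\out\to\H$ such that:
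\begin{itemize}\itemsep0mm
\item[$(i)$] $\M^\out(\Omega_\Fo\otimes\chi)=\chi$ for $\chi\in\H_0^\out$;
\item[$(ii)$] if $(C,K)$ is any outgoing pair, $A_T$ any outgoing family for $\psi\in E(K)\H_1$, and $\Psi$ any configuration avoiding $K$, then
\[
\lim_{r\to\infty}\ \limsup_{T\to\infty}\ \big\|A_T^r\,\M^\out\Psi-\M^\out a^*(\psi)\Psi\big\|=0\ .
\]
\end{itemize}
The vectors $\psi$ in $(ii)$ are total in $E(K)\H_1$, for every outgoing pair. The isometry is Poincar\'e covariant, and $\M^\out(a^*(\psi)\Omega_\Fo\otimes\Omega)=\psi$ for $\psi\in\H_1$. The space $\H_0^\out$ contains the vacuum and all massive one-particle states.
\end{theorem}
\begin{proof}
The isometry of Proposition \ref{fock} satisfies $(i)$, is covariant, and acts as stated on one-particle vectors. To prove $(ii)$, let $D$ be the complement of a closed cap contained in $D_+(C)$. Then $\T(C,K)\subset\R(K,D)$. For $\|\Psi\|=1$, Proposition \ref{strings} $(a)$ shows that $\Phi=\M^\out\Psi$ induces $\omega$ on $\T(C,K)$. By part $(b)$ of that proposition, the vector $\Phi'$ of Lemma \ref{trunc} is $\M^\out a^*(\psi)\Psi$. So $(ii)$ follows from Lemma \ref{trunc}.

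Totality is Proposition \ref{one}. It shows, by induction on the number of particles, that $(i)$ and $(ii)$ determine the isometry on all elementary configurations. The last statement is Proposition \ref{massive}.
\end{proof}

For incoming particles, apply the theorem to the net $W\mapsto\F(-W)$ on the conjugate Hilbert space, with the translations $U(-x)$. This gives $\H_0^\inn\supset\H_{\rm p}$ and $\M^\inn$. Explicitly, one exchanges $D_+$ and $D_-$, translates by $-tn$, and conjugates the phase in \eqref{psi}. Restricting both isometries to $\Fo\otimes\H_{\rm p}$, we obtain the scattering operator
\[
S\equiv\M^{\out\,*}\M^\inn\ .
\]
It is a contraction commuting with the Poincar\'e group, and it is the identity on the vacuum and on one-particle states. It is unitary iff the two restrictions have the same range.

\begin{corollary}\label{cross}
Let $(C,K)$, $A_T$ and $\psi$ be as in Theorem \ref{main} $(ii)$, and let $\Psi,\Psi'$ avoid $K$. Then
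\begin{equation}\label{crossing}
\langle\M^\out a^*(\psi)\Psi',\,Y\M^\out\Psi\rangle=\langle\M^\out\Psi',\,Y\M^\out a^*(\psi)\Psi\rangle\ ,\qquad Y\in\T(C,K)'\ .
\end{equation}
If $A_T\M^\out\Psi$ stays bounded, it converges weakly to $\M^\out a^*(\psi)\Psi$, without truncation.
\end{corollary}
\begin{proof}
The selfadjoint operators $X_j\in\T(C,K)$ of Lemma \ref{trunc} commute with $Y$, and $X_j\M^\out\Psi\to\M^\out a^*(\psi)\Psi$; likewise for $\Psi'$. This gives \eqref{crossing}. For $Y\in\T_{T_0}(C,K)'$ and $T\geq T_0$, we then have
\[
\langle Y\Omega,A_T\M^\out\Psi\rangle=\langle YA_T\Omega,\M^\out\Psi\rangle\longrightarrow\langle Y\psi,\M^\out\Psi\rangle=\langle Y\Omega,\M^\out a^*(\psi)\Psi\rangle\ .
\]
The vectors $Y\Omega$ are dense if $T_0$ is large.
\end{proof}

\section{Infinite spin particles are not produced by local matter}
\label{sec:inf}
Let $\A$ be the von Neumann algebra generated by the algebras $\F(O)$ of all double cones, and put $\H_\loc=[\A\Omega]$. Let $\H_\infty\subset\H_1$ be the closed span of the irreducible infinite spin subrepresentations of $U$. Both subspaces are invariant under $U$ and $\Gamma$.

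We use two known facts. A closed real subspace $H$ is \emph{standard} if $H+iH$ is dense and $H\cap iH=\{0\}$.
\begin{itemize}\itemsep0mm
\item The modular group $\Delta_H^{it}$ commutes with every unitary that maps $H$ onto itself. If $V$ is a one-parameter unitary group with positive generator and $V(u)H\subset H$ for $u\geq0$, then $\Delta_H^{it}V(u)\Delta_H^{-it}=V(e^{-2\pi t}u)$. This is the one-particle form \cite{L} of Borchers' theorem \cite{Bo}.
\item If $U_0$ is irreducible with infinite spin, and $\delta_t$ are the dilation automorphisms of the Poincar\'e group, then the representations $U_0\circ\delta_t$, $t\in\RR$, are pairwise inequivalent \cite[Sects.\ 4 and 8.1]{LMR}.
\end{itemize}

Let $L\subset\H_1$ be the closed \emph{real} span of the vectors $\psi_{A,f}$ of Proposition \ref{one}, for all outgoing pairs whose apex lies in the closed backward cone $\overline V_-$. It is essential here that all string directions occur. The following lemma adapts the dilation argument of \cite{LMR} to this space.

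\begin{lemma}\label{complex}
$\H_\infty\subset L\cap iL$.
\end{lemma}
\begin{proof}
By Proposition \ref{one}, $L+iL$ is dense in $\H_1$. We have $U(x)L\subset L$ for $x\in\overline V_-$. Moreover $L$ is Lorentz invariant: regularity is preserved, and on the light cone $(\Lambda^{-1}p)_0/p_0$ is a positive continuous function of the direction, which can be absorbed into $f$.

The complex subspace $L_0=L\cap iL$ is invariant under all translations. Indeed, for $\xi\in L_0$ and $\eta\perp L_0$, the function $\langle\eta,U(x)\xi\rangle$ vanishes on $V_-$, hence everywhere by positivity of the energy. So $\K=\H_1\ominus L_0$ is $U$-invariant, and $L\cap\K$ is a standard subspace of $\K$.

Let $H$ be its symplectic complement in $\K$. Then $H$ is standard and Lorentz invariant, and $U(x)H\subset H$ for $x\in\overline V_+$. By the first fact above, $\Delta_H^{it}$ commutes with the Lorentz transformations and scales all translations. Thus $U|_\K$ is equivalent to $U|_\K\circ\delta_t$ for all $t$.

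If $\H_\infty\not\subset L_0$, then $\K$ contains an irreducible infinite spin subrepresentation $U_0$, and hence a copy of every $U_0\circ\delta_t$. These uncountably many subspaces are mutually orthogonal by the second fact. This contradicts separability.
\end{proof}

\begin{theorem}\label{noprod}
Every outgoing collision state that contains at least one infinite spin particle is orthogonal to $\H_\loc$. That is,
\[
\M^{\out\,*}\H_\loc\subset\Fo_{\rm fin}\otimes\H_0^\out\ ,
\]
where $\Fo_{\rm fin}\subset\Fo$ is the Fock space over $\H_1\ominus\H_\infty$. Consequently, if $\psi_1,\dots,\psi_k\in\H_1\cap\H_\loc$ and $\chi\in\H_{\rm p}\cap\H_\loc$, then
\[
S(\psi_1\cdots\psi_k\,\chi)\in\Fo_{\rm fin}\otimes\H_{\rm p}\ .
\]
\end{theorem}
\begin{proof}
Let $K$ be a closed cap and $\Psi$ a configuration avoiding $K$. Let $O\subset V_+$ be a double cone and $Y\in Z\F(O)Z^*$. By Lemma \ref{causal}, $Y$ commutes with the tail algebra of every outgoing pair with apex in $\overline V_-$.

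Let $g$ be real and continuous, with support in the interior of $K$, and let $\psi_{A,f}$ be one of the generators of $L$, with $A\in\F(C)$. By a partition of unity, $g(\hat P)\psi_{A,f}=\psi_{A,gf}$ is a finite sum of vectors $\psi_{A,f_j}$, with each $f_j$ supported in a closed cap inside $K\cap D_-(C)$. We apply \eqref{crossing} to each of them. By real linearity and continuity,
\[
\langle\M^\out a^*(\eta)\Psi,\,Y\Omega\rangle=\langle\M^\out\Psi,\,Y\eta\rangle\ ,\qquad\eta\in g(\hat P)L\ .
\]
The left side is antilinear in $\eta$, and the right side is linear. By Lemma \ref{complex}, both therefore vanish for $\eta\in g(\hat P)\H_\infty$. Letting $g$ increase to $1$ on the interior of $K$, we get
\[
\langle\M^\out a^*(\eta)\Psi,\,Y\Omega\rangle=0\ ,\qquad\eta\in E(K)\H_\infty\ .
\]
By translation covariance this holds for every double cone $O$. The vectors $Y\Omega$ then span a dense subspace of $Z\H_\loc=\H_\loc$. As $K$ varies, the configurations $a^*(\eta)\Psi$ are total in the orthogonal complement of $\Fo_{\rm fin}\otimes\H_0^\out$. This proves the first statement.

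For the second, it suffices to show that $\M^\inn(\psi_1\cdots\psi_k\,\chi)\in\H_\loc$. By symmetry we may argue with $\M^\out$. Every double cone is moved into a given spacelike cone $C$ by an open set of translations. So, by the Reeh-Schlieder argument, $\A\cap\F(C)$ has $\H_\loc$ as its cyclic subspace. Taking $B\in\A\cap\F(C)$ in \eqref{diff}, we obtain outgoing families $A_T\in\A$ for a total set of vectors in $E(K)(\H_1\cap\H_\loc)$. Their truncations leave $\H_\loc$ invariant. The claim follows from Theorem \ref{main} $(ii)$, by induction on $k$ for elementary configurations, and then by continuity.
\end{proof}

The restriction to irreducible subrepresentations in the definition of $\H_\infty$ is needed. Without the Bisognano-Wichmann property, a continuous direct integral of infinite spin representations can be locally generated \cite[Sect.\ 7]{LMR}.

\section{Final comments}
\subsection{Free fields and local fields}
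Consider the free Bose net of \cite{BGL} over a massless representation, of finite or infinite spin. Second quantization respects joins and intersections \cite[Prop.\ 9.1]{LMR}. So $\R(D)$ is generated by the Weyl operators ${\rm w}(\xi)$ of a closed real subspace $H_D$, and $E(D)\H_1\subset[H_D]$ by Corollary \ref{create}. For disjoint caps $D_i$ and $\xi_i\in H_{D_i}$, the vectors $\xi_i$ are mutually orthogonal by Lemma \ref{prod}, and
\[
{\rm w}(\xi_1)\Omega\times\dots\times{\rm w}(\xi_k)\Omega\times\Omega={\rm w}(\xi_1)\cdots{\rm w}(\xi_k)\Omega\ .
\]
Differentiating in each $\xi_i$ shows that $\M^\out$ is the identity of Fock space. The same holds for $\M^\inn$, so $S=1$, as it must be.

For a local net in four dimensions, the spherical means used in \cite{B3,AD}, restricted to directions in a cap, are outgoing families in our sense. By Corollary \ref{cross}, whenever they converge on a collision state avoiding that cap, the limit is the one constructed here.

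\subsection{Charged sectors}
For $s\geq3$, Doplicher and Roberts \cite{DR} associate a twisted-local field net on spacelike cones with the cone-localizable covariant sectors of finite statistics of a net of observables. Applied to this net, Theorem \ref{main} gives collision states for massless Wigner particles that carry such charges, whatever their helicity. It is thus the massless counterpart of the collision theory of Buchholz and Fredenhagen \cite{BF}.

\subsection{The Bisognano-Wichmann property}
We have not used this property. When it holds, it relates $S$ to modular theory. Take $s=3$ and $\Gamma=1$. By \cite{GL}, the modular conjugation of a wedge, composed with a rotation, is a PCT operator $\Theta$, with $\Theta\F(W)\Theta=\F(-W)$ and $\Theta U(x)\Theta=U(-x)$. It exchanges outgoing and incoming families. The uniqueness in Theorem \ref{main} then gives
\[
\Theta\,\M^\out=\M^\inn\,\Theta_0\ ,\qquad\Theta_0S\Theta_0=S^*\ ,
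\]
where $\Theta_0$ is the action induced by $\Theta$ on $\Fo\otimes\H_{\rm p}$. So $S$ measures how the modular conjugations differ from the free ones, also for infinite spin.

\section{Outlook}
Whether infinite spin particles interact is now a question about a well-defined operator, canonically attached to every net of the kind proposed in \cite{LMR}. Theorem \ref{noprod} answers a part of it: collisions of locally generated particles do not produce them. We do not know whether $S$ can differ from the identity on states of several infinite spin particles. A proof that it cannot would have to use more than their exclusion from bounded regions.

Two other problems remain outside this paper. We have placed only single massive particles in $\H_0^\out$; collisions of several massive particles without a gap are treated in \cite{Dy} for local fields, under a spectral condition. And in two space dimensions we have assumed Bose or Fermi statistics, leaving aside massless particles with braid group statistics.

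\end{document}
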